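\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Adv}{\mathrm{Adv}}

\begin{document}
\title{A Syndrome-Space Approach to the Leakage Threshold of Shamir's Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A secret sharing scheme is locally leakage resilient if a few bits computed separately from each share say almost nothing about the secret. For Shamir's scheme with $n$ parties over a prime field, rounding the shares to $\frac12\log_2n+O(1)$ bits always breaks secrecy. How many bits are safe has been open. Logarithmic leakage was known to be safe only at threshold rates above $1/2$, and a single bit only down to rate $0.489$.

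We show that over large prime fields the rounding attack is essentially optimal at every constant rate. With random evaluation points and shares of $\mathrm{poly}(n)$ bits, the scheme withstands $m=\frac12\log_2n-\log_2\log_2n-O(1)$ bits of adaptive leakage from every share. Up to this point the best advantage is $\exp(-\Theta(n/4^m))$. For arbitrary evaluation points and every prime $p\ge n^n$, it withstands $\Omega(\log n)$ bits per share.

The proof turns leakage into a count of witnesses with zero syndrome, and bounds that count by the rank reduction that Yuan and Zhu used for proximity gaps. The link between the two is an inverse theorem for Reed--Solomon codes whose losses are all polynomial.
\end{abstract}

\section{Introduction}
Shamir's scheme~\cite{Sha79} shares a secret $s\in\F_p$ by choosing a random polynomial $g$ of degree less than $k$ with $g(0)=s$ and giving $g(\alpha_i)$ to party $i\in[n]$. Fewer than $k$ shares reveal nothing. A side-channel adversary, however, may learn a little about \emph{every} share. In characteristic two, one bit per share can reveal the secret~\cite{GW17}. Benhamouda, Degwekar, Ishai and Rabin~\cite{BDIR21} showed that prime fields behave better when the rate $k/n$ is close to $1$, and conjectured that one bit per share is harmless at every constant rate. Rates below $1/2$ matter most, since secure multiplication of shared secrets needs them.

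Behind this conjecture lies a quantitative question: \emph{how many bits per share can the scheme lose?} There is a simple ceiling. The secret is a sum of $k$ rescaled shares. If each summand is rounded to $m$ bits, the errors add up to about $\sqrt k\,2^{-m}p$, so $m=\frac12\log_2k+O(1)$ bits locate the secret approximately. For additive sharing, which has one linear relation, the bound of~\cite{BDIR21} shows that this is the true threshold. Shamir's scheme at low rate has a large space of linear relations, as well as quadratic and higher-degree ones, and an adversary could hope to combine them.

We prove that over large fields, with random evaluation points, all these relations together lower the threshold by at most $\log_2\log_2n+O(1)$ bits.

\subsection{Related Work}
For one bit of leakage, the admissible rate was lowered in a sequence of works~\cite{BDIR21,MNPW22,KK23,Kas24}, the last reaching $0.668$. Nguyen~\cite{Ngu26} and Sun and Wootters~\cite{SW26} recently passed below $1/2$ by a small constant. They also obtained $\Omega(\log n)$ bits at every fixed rate above $1/2$. Zhang, Wang and Kong~\cite{ZWK26} refined the analysis, which rests on list recovery of the dual code, to reach rate $0.489$ for one bit. These three papers are the closest to ours. The use of Gowers norms for this problem is due to Nguyen~\cite{Ngu24}.

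Other linear schemes have also been studied. Random linear codes are resilient at rates above $1/2$~\cite{MPSW21}, and they give resilient ramp schemes of any rate over fields of size below $n^{1/5}$~\cite{DLM26}. Nielsen and Simkin~\cite{NS20} gave a general attack on schemes with short shares.

We need list recovery with input lists of size polynomial in $n$. The bounds for random Reed--Solomon codes in~\cite{LMS25,BCDZ26} concern lists that are small compared with $n$, so we prove our own. For arbitrary evaluation points we use the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26}; see also~\cite{Jer26,HKS26}.

\subsection{Overview of Our Approach and Contributions}
The formal statements are Theorems~\ref{thm:random} and~\ref{thm:every} and Proposition~\ref{prop:attack}.

\begin{thm}[Informal]
Fix $\kappa\in(0,1)$ and let $k\ge\kappa n$.
\begin{enumerate}
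\item Random evaluation points. If $p\ge2^{n^{O_\kappa(1)}}$, then with high probability Shamir's scheme withstands $\frac12\log_2n-\log_2\log_2n-O_\kappa(1)$ bits of adaptive leakage from every share.
\item Arbitrary evaluation points. If $p\ge n^n$, it withstands $\Omega_\kappa(\log n)$ bits from every share.
\end{enumerate}
In both ranges, $m$ bits give advantage at most $\exp(-\Omega_\kappa(n/4^m))$. Conversely, $m\ge2$ bits always give advantage at least $\frac12\exp(-\pi^2k/4^m)$.
\end{thm}

\paragraph{Counting witnesses.}
We take two ideas from Yuan and Zhu~\cite{YZ26}. The first is to describe a bad event by witness vectors with prescribed syndromes. The second is to bound the number of witnesses by finding a coordinate at which many of them agree and passing to these, which lowers the rank. (A related pruning step appears in~\cite{KRSW23}.) Our witnesses are vectors with zero syndrome and entries in given lists. For random points we measure rank over $\F_p(X)$, as in~\cite{LMS25}. A Wronskian argument in the style of~\cite{GK16} then shows that one step lowers the rank by a constant \emph{factor}. So lists of polynomial size admit only $\exp(O(\log^2n))$ witnesses.

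\paragraph{From leakage to witnesses.}
Suppose that each leakage function is a short combination of polynomial phases. A product of phases can be biased on the code only if its leading coefficients form a witness. Each nontrivial witness contributes at most $\exp(-\Omega(k/4^m))$, and comparing this with the number of witnesses gives the threshold.

The main work is to show that nothing except polynomial phases matters. The general inverse theorems for Gowers norms involve nilsequences and lose too much. We instead lower the degree one step at a time, using the dual--difference interchange of Peluse and Prendiville~\cite{Pel19,PP24}. Each step needs a correlated-agreement theorem (Theorem~\ref{thm:agreement}): if coordinatewise maps send many codewords into the dual code, then most of these maps are affine on a large set.

\begin{rmk}[Comparison with~\cite{Ngu26,SW26,ZWK26}]
Table~\ref{tab} summarizes the results. Our fields are exponentially large, and we prove nothing for primes of polynomial size, where the earlier results apply. We also do not know whether the constant $\frac12$ holds for every evaluation set.
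\end{rmk}

\begin{table}[ht]
\centering
\caption{Leakage tolerated by Shamir's scheme over $\F_p$.}\label{tab}
\begin{tabular}{llll}
\toprule
Source & Rate & Bits per share & Setting\\
\midrule
\cite{ZWK26} & $\ge0.489$ & $1$ & all points, $p>n$\\
\cite{Ngu26,SW26} & $>1/2$ & $\Omega(\log n)$ & \\
Theorem~\ref{thm:every} & any constant & $\Omega(\log n)$ & all points, $p\ge n^n$\\
Theorem~\ref{thm:random} & any constant & $(\frac12-o(1))\log_2n$ & random points, $p\ge2^{n^{O(1)}}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}
\subsection{General Notation}
Let $p$ be prime, $\F=\F_p$ and $e(x)=\exp(2\pi ix/p)$. Norms of functions on $\F$ use the uniform probability measure, and $\langle f,f'\rangle=\E f\overline{f'}$. A function is \emph{bounded} if its modulus is at most $1$. Put $\Delta_yf(x)=f(x+y)\overline{f(x)}$, and write $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_j}$ for a tuple $h$.

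Fix distinct points $\alpha=(\alpha_1,\dots,\alpha_n)$ in $\F$. Let $V_k$ be the space of polynomials of degree less than $k\le n$, and set
\[
\Lambda_k(f)=\E_{g\in V_k}\prod_{i=1}^nf_i(g(\alpha_i)).
\]
Any $k$ of the values $g(\alpha_i)$ are independent and uniform. We use two averaging identities. \emph{Restriction} to $k'\le k$ writes $\Lambda_k(f)$ as the average over $g\in V_k$ of $\Lambda_{k'}$ applied to the translates $f_i(g(\alpha_i)+x)$. \emph{Freezing} a set $W$ with $|W|<k$ uses $Z_W=\prod_{i\in W}(X-\alpha_i)$:
\begin{equation}\label{eq:freeze}
\Lambda_k(f)=\E_{g\in V_k}\Big[\prod_{i\in W}f_i(g(\alpha_i))\cdot\Lambda_{k-|W|}(f^g)\Big].
\end{equation}
Here $f^g_i=1$ for $i\in W$, and $f_i^g(x)=f_i(g(\alpha_i)+Z_W(\alpha_i)x)$ otherwise. In upper bounds, a frozen coordinate therefore costs only $\|f_i\|_1$.

\subsection{Syndromes and witnesses}
For $t>0$, let $H_t$ be the matrix with rows $(\alpha_i^j)_{i\in[n]}$ for integers $0\le j<t$. Its kernel has minimum weight greater than $t$. It consists of the vectors $(w_iP(\alpha_i))_i$ with $\deg P<n-\lceil t\rceil$, where $w_i=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}$.

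\begin{defn}[Witness]
A \emph{witness} for lists $S_1,\dots,S_n\subseteq\F$ is a vector $\lambda\in\prod_iS_i$ with syndrome $H_t\lambda=0$. Let $L(t,\ell)$ be the largest number of witnesses for lists of size at most $\ell$.
\end{defn}

\begin{lemma}\label{lem:erase}
Let $|W|<k$ and $|S_i|\le\ell$. At most $L(k-|W|,\ell)$ vectors $\lambda\in\ker H_k$ have $\lambda_i\in S_i$ for all $i\notin W$.
\end{lemma}
\begin{proof}
The map $\lambda\mapsto(Z_W(\alpha_i)\lambda_i)_i$ sends $\ker H_k$ into $\ker H_{k-|W|}$. It is injective by the weight bound, and the images vanish on $W$.
\end{proof}

\begin{defn}
For $M\ge2$, the tuple $\alpha$ is \emph{$(M,A)$-admissible} if $n\ge A$, $p\ge M^{An}$ and $L(n/A,M^A)\le2^n$.
\end{defn}

Constants may depend on the parameters called $\kappa,\gamma,\tau,d$, but never on $M,n,p$. \emph{Admissible} means $(M,A)$-admissible for a large enough constant $A$. An $(M,A)$-admissible tuple is $(M',A/c)$-admissible for $M\le M'\le M^c$. So we may apply earlier results with $M$ replaced by $M^{O(1)}$. We write $\nu=(d/p)^{1/2^d}$. Admissibility gives $\nu\le M^{-Cn}$ for any desired constant $C$.

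\subsection{Uniformity norms and dual functions}
For $d\ge1$, the Gowers norm is defined by $\|f\|_{U^d}^{2^d}=\E_{h\in\F^{d-1}}|\E_x\Delta_hf(x)|^2$. It dominates $|\E f|$ and is unchanged by multiplication by $e(P)$ with $\deg P<d$. In particular $|\E\, e(P)|\le\nu$ if $1\le\deg P\le d$. If $b_1,\dots,b_s$ are bounded functions on a finite vector space and $b_j$ is invariant under a subspace $U_j$, then $s$ applications of Cauchy--Schwarz give
\begin{equation}\label{eq:box}
|\E\,Fb_1\cdots b_s|^{2^s}\le\E_x\E_{h_1\in U_1,\dots,h_s\in U_s}\Delta_hF(x).
\end{equation}

Let $\cP_d$ be the set of functions $\zeta e(P)$ with $|\zeta|\le1$ and $\deg P\le d$. Let $\cD_d$ be the set of \emph{dual functions}
\[
a(x)=\E_{h\in\F^d}\,\theta(h)\prod_{\omega\in\{0,1\}^d\setminus\{0\}}u_\omega(x+\omega\cdot h),\qquad\theta,u_\omega\text{ bounded}.
\]
We call $u_{(1,0,\dots,0)}$ the \emph{first slot} of $a$. Note that $\cD_0=\cP_0$. For $d\ge1$ let $\cE_d=\{e(\lambda x^d)b:\lambda\in\F,\ b\in\cD_{d-1}\}$. For a set $\cA$ of functions put $\|f\|_\cA=\sup_{a\in\cA}|\langle f,a\rangle|$. Finally, $[f]_{d,\lambda}$ is the largest $|\langle f,e(P)\rangle|$ over $P=\lambda x^d+(\text{lower terms})$.

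\begin{lemma}\label{lem:dual}
Let $d\ge1$.
\begin{enumerate}
\item We have $\cP_d\subseteq\cE_d\subseteq\cD_d$. All three sets are closed under substitutions $x\mapsto b+vx$ with $v\ne0$, and $\cD_d$ is closed under multiplication by $\cP_d$.
\item If $f$ is bounded, then $\|f\|_{U^{d+1}}^{2^{d+1}}\le\|f\|_{\cD_d}$.
\item We have $[a]_{d,\lambda}\le\|u\,e(-\lambda x^d)\|_{U^d}$ if $u=a$, and also if $a\in\cD_d$ has first slot $u$.
\item For $a\in\cD_d$ put $a^{(y)}(x)=\E_h\prod_{\omega\ne0}\Delta_yu_\omega(x+\omega\cdot h)$. Then $a^{(y)}\in\cD_{d-1}$, and for $d\ge2$ its first slot is $\Delta_yu$, where $u$ is that of $a$. For $a_i\in\cD_d$, any function $\Phi$ on $V_k$ and any subspace $V\subseteq V_k$,
\[
\Big|\E_g\Phi(g)\prod_ia_i(g(\alpha_i))\Big|^2\le\E_{y\in V}\E_g\,\Delta_y\Phi(g)\prod_ia_i^{(y(\alpha_i))}(g(\alpha_i)).
\]
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:aux}. We also use three standard facts on finite subsets of abelian groups~\cite{TV06}.
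\begin{itemize}
\item Ruzsa's triangle inequality: $|X-Z|\le|X-Y|\,|Y-Z|/|Y|$.
\item The Pl\"unnecke--Ruzsa inequality: if $|X-X|\le K|X|$, then $|X+X-X-X|\le K^4|X|$.
\item The Balog--Szemer\'edi--Gowers theorem: if $K\ge2$ and $x_1-x_2=x_3-x_4$ has at least $|X|^3/K$ solutions in $X$, then some $X'\subseteq X$ has $|X'|\ge K^{-O(1)}|X|$ and $|X'-X'|\le K^{O(1)}|X'|$.
\end{itemize}

\section{Rank Reduction for Syndrome Witnesses}
We first replace the evaluation points by indeterminates $z=(z_1,\dots,z_n)$. View $\F[z][X]$ inside the $\F(X)$-vector space $\F(X)[z]$. Let $\varphi_i$ be the $\F(X)$-linear map that substitutes $X$ for $z_i$. Two polynomials $P,P'\in\F[z][X]$ agree at $X=z_i$ exactly when $\varphi_i(P)=\varphi_i(P')$.

\begin{lemma}\label{lem:wronskian}
Let $P_1,\dots,P_D\in\F[z][X]$ have $X$-degree at most $(1-\tau)n$ and be independent over $\F(X)$. Their span $U$ satisfies
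\[
\sum_{i=1}^n\dim(U\cap\ker\varphi_i)\le D\big((1-\tau)n+\log_2D\big).
\]
\end{lemma}
\begin{proof}
Let $\partial^\beta$ be the Hasse derivatives in $z$, and put $R_\beta=(\partial^\beta P_1,\dots,\partial^\beta P_D)$. These rows span $\F(X,z)^D$. Indeed, a vector $c$ orthogonal to all of them gives $\sum_ac_aP_a(X,z+z')=0$ identically in $z'$. Substituting $z'-z$ for $z'$ shows that the coefficient vectors of the $P_a$ are dependent over $\F(X,z)$, hence over $\F(X)$.

Order the indices by the graded lexicographic order. Let $B$ be the set of $\beta$ for which $R_\beta$ is not spanned by earlier rows, so that $|B|=D$. Suppose $\beta\in B$, and obtain $\beta'$ by setting some coordinates of $\beta$ to zero. If $R_{\beta'}$ were a combination of earlier rows, then applying $\partial^{\beta-\beta'}$ and the Leibniz rule would express $R_\beta$ by earlier rows. So $\beta'\in B$. Hence each $\beta\in B$ has at most $\log_2D$ nonzero coordinates, and the numbers $b_i=|\{\beta\in B:\beta_i>0\}|$ sum to at most $D\log_2D$.

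The determinant $\det(R_\beta)_{\beta\in B}$ is a nonzero polynomial of $X$-degree at most $D(1-\tau)n$. Fix $i$ and let $\delta_i=\dim(U\cap\ker\varphi_i)$. Change the basis of $U$ so that $\delta_i$ basis vectors are divisible by $z_i-X$. This multiplies the determinant by a nonzero element of $\F(X)$. In rows with $\beta_i=0$, the corresponding $\delta_i$ entries are divisible by $z_i-X$. So the determinant vanishes to order at least $\delta_i-b_i$ along $X=z_i$. Summing over $i$ gives $\sum_i(\delta_i-b_i)\le D(1-\tau)n$.
\end{proof}

The \emph{rank} of a set $\cS\subseteq\F[z][X]$ is the dimension over $\F(X)$ of the span of its differences.

\begin{thm}[Rank reduction]\label{thm:reduce}
Assume $\ell\ge2$ and $\log_2(2\ell/\tau+1)\le\tau n/2$. Let $\cS$ be a finite set of polynomials of $X$-degree at most $(1-\tau)n$, with $|\varphi_i(\cS)|\le\ell$ for all $i$ and with rank $D\ge1$. Then $D\le2\ell/\tau$, and some $\cS'\subseteq\cS$ with $|\cS'|\ge|\cS|/\ell$ has rank at most $(1-\tau/2)D$. Consequently $|\cS|\le\ell^{1+(2/\tau)\ln(2\ell/\tau)}$.
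\end{thm}
\begin{proof}
Let $U$ be spanned by $D'=\min(D,\lfloor2\ell/\tau\rfloor+1)$ independent differences. Lemma~\ref{lem:wronskian} gives an $i$ with $\dim(U\cap\ker\varphi_i)\le(1-\tau/2)D'$. Then $\tau D'/2\le\dim\varphi_i(U)\le\ell$, so $D'=D\le2\ell/\tau$. Let $\cS'$ be the largest fibre of $\varphi_i$ on $\cS$. Its differences lie in $U\cap\ker\varphi_i$, which proves the first claim. After at most $1+(2/\tau)\ln(2\ell/\tau)$ repetitions the rank is zero and one polynomial remains.
\end{proof}

\begin{thm}\label{thm:count-random}
Fix $\tau\in(0,1)$ and an integer $a\ge1$. Let $n$ be large and $p\ge2^{n^{a+3}}$. A uniformly random tuple $\alpha$ of distinct nonzero elements satisfies $L(\tau n,n^a)\le\exp(O_{a,\tau}(\log^2n))$ with probability at least $1-2^{-n}$.
\end{thm}
\begin{proof}
Put $\ell=n^a$ and regard the list entries as $n\ell$ unknowns $x_{i,b}$. A word $w\in[\ell]^n$ imposes the equations $\sum_ix_{i,w_i}z_i^j=0$ for $0\le j<\tau n$. The matrix of all these equations has at most $n\ell^n$ rows and $n\ell$ columns. It has $2^{O(n^{a+2}\log n)}$ minors, each of degree at most $n^2\ell$. Apply the Schwartz--Zippel lemma, and note that independent points are distinct and nonzero with probability at least $1/2$. With probability at least $1-2^{-n}$, no nonzero minor vanishes at $\alpha$.

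Fix such an $\alpha$ and lists $x^\circ$, and choose one word for each witness. The equations of these words have the same rank at $\alpha$ as over $\F(z)$. Choose a maximal minor that is nonzero at $\alpha$. Give the unknowns outside it their values in $x^\circ$, and solve by Cramer's rule. This gives a solution $x(z)$ over $\F(z)$ with $x(\alpha)=x^\circ$.

The vectors $(x_{i,w_i}(z))_i$ are distinct, because their values at $\alpha$ are distinct. They have zero syndrome at the points $z$, so they correspond to polynomials over $\F(z)$ of degree less than $(1-\tau)n$ taking at most $\ell$ values at each $z_i$. Clear denominators and apply Theorem~\ref{thm:reduce}.
\end{proof}

For arbitrary points the same reduction runs on the dimension of a variety. We defer the proof to Appendix~\ref{app:every}.

\begin{thm}\label{thm:count-every}
For each $\tau\in(0,1)$ there is $C$ such that $L(\tau n,\ell)\le n^{\ell^C}$ for every $\alpha$, whenever $\ell\ge2$ and $\ell^C\le n<p$.
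\end{thm}

\section{Correlated Agreement for Coordinatewise Maps}
Call $\Gamma\subseteq\F^2$ \emph{$K$-regular} if $|\Gamma|\ge p/K$, each vertical line meets $\Gamma$ in at most $K$ points, and $|\Gamma-\Gamma|\le K|\Gamma|$. Write $m\Gamma=\{m\mathbf a:\mathbf a\in\Gamma\}$ for $m\in\F$. As in the sum-product argument of~\cite{BKT04}, we show that the set of dilates with small sumset is large.

\begin{thm}\label{thm:agreement}
Fix $\kappa,\gamma>0$. Let $K\ge2$, let $\alpha$ be $(K,A)$-admissible for a large constant $A$, and let $\kappa n\le k\le n/2$. Let $I\subseteq[n]$ have $|I|\ge n-k/4$, and let $\Gamma_i$ be $K$-regular for $i\in I$. Suppose $\cY\subseteq V_k\times\ker H_k$ consists of at least $K^{-n}p^k$ pairs $(y,\xi)$ with distinct $y$, each satisfying $(y(\alpha_i),\xi_i)\in\Gamma_i$ for all $i\in I$. Then for all but $\gamma n$ indices $i\in I$, some line contains $K^{-O(1)}p$ points of $\Gamma_i$.
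\end{thm}
\begin{proof}
Put $\gamma'=\min(\gamma/2,\kappa/4)$, $B=K^{8/\gamma'}$ and $\sigma_i(m)=|\Gamma_i-m\Gamma_i|/|\Gamma_i|\ge1$. We claim that for every $m\in\F$, fewer than $\gamma'n$ indices have $\sigma_i(m)>B$. This is clear for $m=0$. Assume it for $m$, and let $m'=m+1\ne0$.

Take $i$ with $\sigma_i(m)\le B$ and write $\Gamma=\Gamma_i$. Let $Z$ be a vertical fibre of $\Gamma-m'\Gamma$. Let $\Gamma^\circ$ contain one point from each nonempty vertical fibre of $\Gamma$. Then
\[
|Z|\frac{|\Gamma|}K\le|Z+\Gamma^\circ|\le|\Gamma+\Gamma-\Gamma-m\Gamma|\le\frac{|\Gamma+\Gamma-\Gamma-\Gamma|\,|\Gamma-m\Gamma|}{|\Gamma|}\le K^4B|\Gamma|.
\]
So $|Z|\le K^5B$. Now fix the first component of an element of $\cY-m'\cY$. Its second component lies in $\ker H_k$, and outside at most $k/2$ coordinates its entries lie in lists of size $K^5B$. Lemma~\ref{lem:erase} and admissibility give $|\cY-m'\cY|\le2^np^k$.

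Let $T\subseteq I$ have size $k$ and put $\Gamma_T=\prod_{i\in T}\Gamma_i$. The projection $\cY_T\subseteq\Gamma_T$ of $\cY$ has the same size as $\cY$. Since $(p/K)^k\le|\Gamma_T|\le(Kp)^k$, we have
\[
|\cY_T|\ge K^{-2n}|\Gamma_T|,\qquad|\Gamma_T-\cY_T|\le K^n|\Gamma_T|,\qquad|\cY_T-m'\cY_T|\le K^{2n}|\Gamma_T|.
\]
Two uses of the triangle inequality give
\[
|\Gamma_T-m'\Gamma_T|\le\frac{|\Gamma_T-\cY_T|^2\,|\cY_T-m'\cY_T|}{|\cY_T|^2}\le K^{8n}|\Gamma_T|.
\]
Thus $\prod_{i\in T}\sigma_i(m')\le K^{8n}$ for every such $T$, which gives the claim for $m'$. Since $p$ is prime, the induction reaches every $m$.

By averaging, all but $2\gamma'n$ indices have $\sigma_i(m)\le B$ for at least $p/2$ values of $m$. Fix such an index. For each such $m$, Cauchy--Schwarz gives at least $|\Gamma|^3/B$ solutions of $\mathbf a-\mathbf a'=m(\mathbf b-\mathbf b')$ in $\Gamma$. Only $|\Gamma|^2$ of them have $\mathbf b=\mathbf b'$, and each of the others determines $m$. Since $|\Gamma|\ge2B$, there are at least $p|\Gamma|^3/(4B)$ quadruples with $\mathbf b\ne\mathbf b'$ and $\mathbf a\in\mathbf a'+\F(\mathbf b-\mathbf b')$. Fixing $\mathbf a',\mathbf b,\mathbf b'$ gives a line with at least $p/(4B)$ points of $\Gamma$.
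\end{proof}

The regular sets come from the next lemma. Its first part is Gowers's argument on additive quadruples~\cite{Gow01}. The proof is in Appendix~\ref{app:aux}.

\begin{lemma}\label{lem:spectrum}
For $d\ge2$ there is $C$ with the following property. Let $N\ge2$, $K=N^C<p$, and let $u$ be bounded. Put
\[
\Gamma(u)=\{(y,\xi):\|\Delta_yu\cdot e(-\xi x^{d-1})\|_{U^{d-1}}\ge1/N\}.
\]
\begin{enumerate}
\item $\Gamma(u)$ is the union of at most $K$ sets that are $K$-regular and a remainder of size less than $p/N$.
\item If a line contains $\beta p>K$ points of $\Gamma(u)$, then $\|u\|_{\cE_d}\ge\beta/K$.
\end{enumerate}
\end{lemma}

\section{Equidistribution of Reed--Solomon Codes}
We begin with the passage from biased phases to witnesses.

\begin{lemma}\label{lem:syndrome}
Let $d\ge1$ and $|W|\le k$. Let $f_i$ be bounded for $i\in W$, and let $f_i=e(\lambda_ix^d)b_i$ with $b_i\in\cD_{d-1}$ for $i\notin W$. Then either $|\Lambda_k(f)|\le\nu$, or $(\lambda_i)_{i\notin W}$ extends to a vector in $\ker H_k$. Moreover, for any $\lambda\in\ker H_k$ and any functions $f_i$,
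\begin{equation}\label{eq:untwist}
\Lambda_k(f)=\E_{g\in V_k}\,\Lambda_{\lfloor k/d\rfloor}\Big(\big(f_i(g(\alpha_i)+x)\,e(-\lambda_ix^d)\big)_i\Big).
\end{equation}
\end{lemma}
\begin{proof}
Put $\Phi(g)=e(\sum_{i\notin W}\lambda_ig(\alpha_i)^d)\prod_{i\in W}f_i(g(\alpha_i))$. Apply Lemma~\ref{lem:dual}(4) $d-1$ times, with $V$ the constant polynomials. The dual functions become constants, so
\[
|\Lambda_k(f)|^{2^{d-1}}\le\E_{y\in\F^{d-1}}|\E_g\Delta_y\Phi(g)|.
\]
Here $\Delta_y\Phi(g)$ is $e(d!\,y_1\cdots y_{d-1}\sum_{i\notin W}\lambda_ig(\alpha_i))$ times a function of the values of $g$ on $W$.

Suppose the functional $g\mapsto\sum_{i\notin W}\lambda_ig(\alpha_i)$ is nonzero on some $g\in V_k$ vanishing on $W$. Then the inner average is zero unless $y_1\cdots y_{d-1}=0$, and $|\Lambda_k(f)|\le\nu$. Otherwise the functional is a combination of evaluations on $W$, which gives the extension.

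For~\eqref{eq:untwist}, restrict to $\lfloor k/d\rfloor$ and use $\sum_i\lambda_ih(\alpha_i)^d=0$ for $h\in V_{\lfloor k/d\rfloor}$.
\end{proof}

\begin{lemma}\label{lem:phases}
Let $d\ge1$, $t=\lfloor k/d!\rfloor\ge1$ and $|W|\le t/2$. Let $f_i$ be bounded for $i\in W$. For $i\notin W$ let $f_i=\sum_Pc_{i,P}e(P)$ be a sum over at most $\ell$ polynomials of degree at most $d$, no two differing by a constant. Let $\beta_i(\lambda)$ be the largest $|c_{i,P}|$ among those $P$ with $x^d$-coefficient $\lambda$, or $0$ if there is none. Then
\[
|\Lambda_k(f)|\le L(t/2,\ell)^d\max_{\lambda\in\ker H_k}\prod_{i\notin W}\beta_i(\lambda_i)\prod_{i\in W}[f_i]_{d,\lambda_i}+\nu\prod_{i\notin W}\sum_P|c_{i,P}|.
\]
\end{lemma}
\begin{proof}
Expand, and group the terms by their vector of $x^d$-coefficients. If this vector does not extend to $\ker H_k$, then by Lemma~\ref{lem:syndrome} each term of the group is at most $\nu$ times the modulus of its coefficient. By Lemma~\ref{lem:erase}, at most $L(t/2,\ell)$ groups remain.

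Apply~\eqref{eq:untwist} to each remaining group. Outside $W$ the phases now have degree at most $d-1$. They remain distinct modulo constants, and their coefficients keep their moduli. On $W$ the new functions have $\cP_{d-1}$-norm $[f_i]_{d,\lambda_i}$. If $d=1$, the functions outside $W$ are constant and the bound follows from independence on $W$. If $d>1$, it follows by induction, since $t$ is unchanged.
\end{proof}

A \emph{class} is a set of bounded functions, given for each $p$, that contains $1$ and is closed under invertible affine substitutions.

\begin{defn}[Control]
A class $\cA$ \emph{controls} a class $\cF$ \emph{at rate $\kappa$} if for every sufficiently small $\gamma>0$ there is $C$ such that the following holds. Let $\alpha$ be $(M,C)$-admissible, $k\ge\kappa n$ and $|T|=\lceil\gamma n\rceil$. Let $f_i\in\cF$ for $i\notin T$, and let $f_i$ be bounded with $\|f_i\|_\cA\le M^{-C}$ for $i\in T$. Then $|\Lambda_k(f)|\le M^{-n}$.
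\end{defn}

Control lets us replace almost all functions by structured ones. The three-part splitting in the next proof is a variant of one in~\cite{Pel19}.

\begin{lemma}\label{lem:decompose}
Suppose $\cA\subseteq\cF$ controls $\cF$ at rate $\kappa/4$, and let $0<\gamma\le\kappa/8$. There is $C$ such that the following holds for admissible $\alpha$, $k\ge\kappa n$ and $|W_0|\le\kappa n/4$. Let the $f_i$ be bounded, with $f_i\in\cF$ for $i\notin W_0$. Then one can write $f_i=f_i^\sharp+f_i^\flat$ for $i\notin W_0$ so that:
\begin{enumerate}
\item $f_i^\sharp$ is a combination of at most $M^C$ members of $\cA$, with coefficients of total modulus at most $M^C$, and $\|f_i^\flat\|_\cA\le1/M$;
\item $|\Lambda_k(f)-\sum_W\Lambda_k(f^W)|\le M^{-n}$, where $W$ runs over a family of sets disjoint from $W_0$ and of size at most $\gamma n$. Here $f^W_i$ is $f_i$ on $W_0$, $f_i^\flat$ on $W$, and $f_i^\sharp$ elsewhere.
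\end{enumerate}
\end{lemma}
\begin{proof}
\emph{One function.} Given $B\ge1$ and $\eta>0$, we write a bounded $f$ as $f^\sharp+f'+f''$. Here $f^\sharp$ will be a combination of at most $\eta^{-2}$ members of $\cA$ with coefficients of modulus $\eta$, and
\[
\|f'\|_1\le\tfrac1{2B},\qquad\|f''\|_\infty\le B,\qquad\|f''\|_2\le1,\qquad\|f''\|_\cA\le\eta.
\]
Let $\psi(w)$ be the nearest point to $w\in\mathbb C$ in the disc of radius $B$. Put $\Theta(w)=\frac12|\psi(w)|^2+B|w-\psi(w)|$. The gradient of $\Theta$ is the $1$-Lipschitz map $\psi$, so $\Theta(w-v)\le\Theta(w)-\mathrm{Re}(\psi(w)\bar v)+\frac12|v|^2$.

Start with $\rho=f$, for which $\E\Theta(\rho)\le\frac12$. While some $a\in\cA$ has $|\langle\psi(\rho),a\rangle|>\eta$, subtract from $\rho$ the multiple $\zeta a$ with $|\zeta|=\eta$ and the matching argument. Each step lowers $\E\Theta(\rho)$ by at least $\eta^2/2$. At the end put $f''=\psi(\rho)$ and $f'=\rho-\psi(\rho)$. The bounds follow from $\E\Theta(\rho)\le\frac12$. Also $\|f^\sharp\|_1\le3$. We set $f^\flat=f'+f''$.

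\emph{All functions.} Split $[n]\setminus W_0$ into $J=\lceil8/\kappa\rceil$ blocks of size at most $\kappa n/4$. Take $\gamma'\le\gamma/J$ so small that control applies with $\gamma'/2$. Process the blocks in order. In each block, expand $f_i=f_i^\sharp+f_i^\flat$ and discard the terms with more than $\gamma'n$ flat factors there.

Let $N=M^{O(1)}$, $N\ge1$, bound the sup norms and coefficient sums of the pieces from earlier blocks. Expanding $f^\flat=f'+f''$ in the current block splits the discarded terms into at most $4^n$ terms. Each has at least $\gamma'n/2$ factors $f'$ or at least $\gamma'n/2$ factors $f''$.

In the first case, independence on the block bounds the term by $(3N)^nB^{-\gamma'n/2}$. Choose $B=M^{O(1)}\ge M$ so that this is at most $(8M)^{-n}$.

In the second case, let $T$ be a set of $\lceil\gamma'n/2\rceil$ coordinates carrying $f''$. Freeze the rest of the block, $W_0$, and the earlier flat coordinates. This leaves dimension at least $\kappa n/4$. Expand the earlier sharp factors into members of $\cA\subseteq\cF$, and divide the functions on $T$ by $B$. These steps cost at most $(3NB)^n$. Apply control with $24MNB$ in place of $M$. For a suitable $\eta=M^{-O(1)}\le1/(2M)$, the term is again at most $(8M)^{-n}$.

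The total error is at most $J(2M)^{-n}\le M^{-n}$. There are only $J$ blocks, so all parameters stay polynomial in $M$.
\end{proof}

\begin{cor}\label{cor:transitive}
If $\cA\subseteq\cF$ controls $\cF$ at rate $\kappa/4$, and $\cB$ controls $\cA$ at rate $\kappa/2$, then $\cB$ controls $\cF$ at rate $\kappa$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:decompose} with $W_0=T$, $\gamma=\kappa/8$ and $M^2$ in place of $M$. In each of the at most $2^n$ terms, freeze $W$ and expand the sharp factors. This costs $M^{O(n)}$, leaves members of $\cA$ outside $T$, and preserves the $\cB$-norms on $T$. Now use that $\cB$ controls $\cA$, with a large constant power of $M$.
\end{proof}

Control by polynomial phases improves to an inequality with no loss in the exponent.

\begin{prop}\label{prop:sharp}
Let $d\ge1$, and suppose $\cP_d\subseteq\cF$ controls $\cF$ at rate $\kappa/4$. Put $\kappa'=\kappa/(8\cdot d!)$. Let $\alpha$ be admissible, $k\ge\kappa n$ and $|W_0|\le\kappa'n$. If the $f_i$ are bounded and $f_i\in\cF$ for $i\notin W_0$, then some $\lambda\in\ker H_k$ satisfies
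\[
|\Lambda_k(f)|\le2L(\kappa'n,M^{O(1)})^d\prod_{i=1}^n\big([f_i]_{d,\lambda_i}+1/M\big).
\]
\end{prop}
\begin{proof}
Put $\delta=1/M$ and $\varepsilon=\delta^2/4$. Let $\Pi\ge\delta^n$ be the maximum of the product on the right over $\lambda\in\ker H_k$. Apply Lemma~\ref{lem:decompose} with $\gamma=\kappa'$ and $1/\varepsilon$ in place of $M$. In $f_i^\sharp$, merge phases that differ by a constant. Distinct phases have inner product at most $\nu$, so a phase with $x^d$-coefficient $\mu$ has a coefficient of modulus at most
\[
[f_i]_{d,\mu}+\varepsilon+\nu M^{O(1)}\le[f_i]_{d,\mu}+\delta/2.
\]

Apply Lemma~\ref{lem:phases} to $f^W$ with the set $W\cup W_0$, after scaling the flat factors to be bounded. Write $L=L(\kappa'n,M^{O(1)})$. For $0\le x\le1$ we have $x+\delta/2\le(1-\delta/4)(x+\delta)$ and $\varepsilon\le(\delta/4)(x+\delta)$. Therefore
\[
|\Lambda_k(f^W)|\le L^d\,\Pi\,(\delta/4)^{|W|}(1-\delta/4)^{n-|W|}+\nu M^{O(n)}.
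\]
The main terms sum over $W$ to at most $L^d\Pi$. All the errors together are at most $2\varepsilon^n\le\Pi$.
\end{proof}

\begin{thm}[Degree lowering]\label{thm:lowering}
For every $d\ge0$, the class $\cP_d$ controls $\cD_d$ at every rate.
\end{thm}
\begin{proof}
For $d=0$ we have $|\Lambda_k(f)|\le\prod_{i\in T}|\E f_i|$. Let $d\ge1$ and assume the theorem for $d-1$.

\emph{Step 1: $\cP_d$ controls $\cE_d$ at every rate.} By Lemma~\ref{lem:syndrome} with $W=T$, either $|\Lambda_k(f)|\le\nu$ or we may apply~\eqref{eq:untwist}. Afterwards the functions outside $T$ lie in $\cD_{d-1}$. Those on $T$ have $\cP_{d-1}$-norm at most $\|f_i\|_{\cP_d}$. The inductive hypothesis at rate $\kappa/(2d)$ applies.

If $d=1$ this finishes the proof. Indeed $\cE_1=\cP_1$, and the convolution $\E_h\theta(h)u(x+h)$ has Fourier coefficients of total modulus at most $1$. For $d\ge2$, Corollary~\ref{cor:transitive} reduces the theorem to the next step.

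\emph{Step 2: $\cE_d$ controls $\cD_d$ at every rate.} By restriction we may assume $\kappa\le1/4$ and $k=\lceil\kappa n\rceil$. Let $\gamma$ be small and $\gamma'=\gamma/4$. Suppose $|\Lambda_k(f)|>M^{-n}$. We must find $i\in T$ with $\|f_i\|_{\cE_d}\ge M^{-O(1)}$. Put $u_i=f_i$ for $i\in T$, and let $u_i$ be the first slot of $f_i$ otherwise.

For $y\in V_k$ define $f^y_i=\Delta_{y(\alpha_i)}f_i$ on $T$, and $f_i^y=f_i^{(y(\alpha_i))}\in\cD_{d-1}$ elsewhere. Lemma~\ref{lem:dual}(4) gives $\E_y|\Lambda_k(f^y)|\ge M^{-2n}$. So at least an $M^{-3n}$ fraction of $y$ have $|\Lambda_k(f^y)|\ge M^{-3n}$.

Let $N$ be a large constant power of $M$. For each such $y$, apply Proposition~\ref{prop:sharp} with degree $d-1$, $\cF=\cD_{d-1}$, $W_0=T$ and $N$ in place of $M$. By admissibility, it gives $\xi\in\ker H_k$ with
\[
2^{dn}\prod_i\big([f_i^y]_{d-1,\xi_i}+1/N\big)\ge M^{-3n}.
\]
Every factor is at most $2$. So if $N$ is large enough, all but $\gamma'n$ indices have $[f_i^y]_{d-1,\xi_i}\ge1/N$. For these indices Lemma~\ref{lem:dual}(3) gives $(y(\alpha_i),\xi_i)\in\Gamma(u_i)$.

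Decompose each $\Gamma(u_i)$ by Lemma~\ref{lem:spectrum}. Consider the $y$ for which at least $\gamma'n$ of the values $y(\alpha_i)$ are first coordinates of points in the remainders. By $k$-wise independence they form a fraction at most $2^nN^{-\gamma'n}\le M^{-3n}/2$. Discard them. Each remaining pair $(y,\xi)$ lies in a regular piece at all but $2\gamma'n$ coordinates. There are $M^{O(n)}$ ways to choose the exceptional coordinates and the pieces, so $M^{-O(n)}p^k$ pairs share one choice.

Theorem~\ref{thm:agreement} now applies with $K=M^{O(1)}$ and $\gamma'$. For all but $3\gamma'n<|T|$ indices $i\in[n]$, some line contains $M^{-O(1)}p$ points of $\Gamma(u_i)$. One such index lies in $T$, and Lemma~\ref{lem:spectrum}(2) completes the proof.
\end{proof}

\begin{thm}\label{thm:inequality}
For $\kappa\in(0,1)$ and $d=\lceil48/\kappa\rceil$ there is $A$ such that the following holds. If $\alpha$ is $(M,A)$-admissible, $k\ge\kappa n$ and the $f_i$ are bounded, then
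\[
|\Lambda_k(f)|\le2L(n/A,M^A)^d\prod_{i=1}^n\big(\|f_i\|_{\cP_d}+1/M\big).
\]
\end{thm}
\begin{proof}
Let $\cF$ be the class of all bounded functions. We first check that $\cD_d$ controls $\cF$ at rate $\kappa/16$. Let $k\ge\kappa n/16$ and $|T|\le k/2$. Split $[n]\setminus T$ into $d+1$ groups of size at most $k/2$. Let $U_j\subseteq V_k$ consist of the polynomials vanishing on group $j$. A random member of $U_j$ has independent uniform values on $T$. So~\eqref{eq:box} gives $|\Lambda_k(f)|\le\prod_{i\in T}\|f_i\|_{U^{d+1}}$, and control follows from Lemma~\ref{lem:dual}(2).

By Theorem~\ref{thm:lowering} and Corollary~\ref{cor:transitive}, $\cP_d$ controls $\cF$ at rate $\kappa/4$. Apply Proposition~\ref{prop:sharp} with $W_0=\emptyset$.
\end{proof}

\begin{cor}\label{cor:boxes}
For $\kappa\in(0,1)$ there is $A$ such that the following holds. Let $0<\mu\le1/2$, let $\alpha$ be $(1/\mu,A)$-admissible, and let $k\ge\kappa n$. If $A_i\subseteq\F$ has density $\mu_i\ge\mu$ for each $i$, then
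\[
\left|\frac{\Pr_{g\in V_k}[g(\alpha_i)\in A_i\text{ for all }i]}{\mu_1\cdots\mu_n}-1\right|\le3L(n/A,\mu^{-A})^A\exp(-\mu^2n/A).
\]
\end{cor}
\begin{proof}
Let $d$ be as in Theorem~\ref{thm:inequality} and put $\rho=\mu^2/(32d^2)$. Let $1\le\deg P\le d$ and $\vartheta=\pi\mu/(4d)$. The polynomial $P$ takes each value at most $d$ times. So at most $d(\vartheta p/\pi+1)\le\mu p/2$ points $x$ have $e(P(x))$ within angle $\vartheta$ of any given direction. It follows that
\[
|\E_{x\in A_i}e(P(x))|\le1-\tfrac12(1-\cos\vartheta)\le1-2\rho.
\]

For $w\in\mathbb C$ put $f_{i,w}=1+w(1_{A_i}/\mu_i-1)$ and $G(w)=\Lambda_k((f_{i,w})_i)$. Let $|w|=1+\rho$. Then $f_{i,w}$ has mean $1$. Its correlation with a nonconstant phase is at most $3\nu+(1+\rho)(1-2\rho)\le1$. Also $\|f_{i,w}\|_\infty\le3/\mu$. Apply Theorem~\ref{thm:inequality} to $\mu f_{i,w}/3$ with $M=12/(\kappa\rho\mu)=\mu^{-O(1)}$. Writing $L$ for the resulting witness count, we get
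\[
|G(w)|\le2L^d(1+\kappa\rho/4)^n\le2L^d\exp(\rho k/4).
\]

By $k$-wise independence, the polynomial $G(w)-1$ is divisible by $w^{k+1}$. The maximum principle gives
\[
|G(1)-1|\le3L^d\exp(\rho k/4)(1+\rho)^{-k}\le3L^d\exp(-\rho k/4).
\]
Finally, $G(1)$ is the ratio in the statement.
\end{proof}

\section{Leakage Threshold of Shamir's Scheme}
From now on the $\alpha_i$ are nonzero. In an \emph{$m$-bit leakage protocol} the parties broadcast bits one at a time. The transcript so far determines who speaks next or whether to stop. Each bit depends on the transcript and on the speaker's share, and each party sends at most $m$ bits. Ordinary local leakage is the non-adaptive case. Let $\Adv_m(\alpha,k)$ be the largest statistical distance between the transcripts for two secrets, over all such protocols. Randomized protocols are mixtures of these and do no better.

\begin{prop}\label{prop:leak}
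For $\kappa\in(0,1)$ there is $A$ such that, if $m\ge1$, $\alpha$ is $(2^m,A)$-admissible and $\kappa n\le k\le n$, then
\[
\Adv_m(\alpha,k)\le A\cdot L(n/A,2^{Am})^A\exp\!\big(-n/(A4^m)\big).
\]
\end{prop}
\begin{proof}
The share vectors producing a given transcript form a box $\prod_iA_i$. Call a side \emph{small} if its density is less than $\mu=2^{-m-8/\kappa}$.

First run the protocol on independent uniform shares. Fix $W\subseteq[n]$ and the shares outside $W$. At most $2^{m|W|}$ transcripts remain possible, so all sides in $W$ are small with probability at most $(2^m\mu)^{|W|}=2^{-8|W|/\kappa}$. A union bound shows that, with probability at least $1-2^{-n}$, the transcript has fewer than $\kappa n/4$ small sides. Call such a transcript typical.

Now fix a secret $s$. The shares are $s+\alpha_ih(\alpha_i)$ with $h$ uniform in $V_{k-1}$. For a typical transcript, freeze the small sides using~\eqref{eq:freeze}. The remaining dimension is at least $\kappa n/2$, and affine substitutions preserve densities. By Corollary~\ref{cor:boxes} at rate $\kappa/2$, the transcript has $1\pm\varepsilon$ times its probability under uniform shares, where $\varepsilon$ is the bound of that corollary. So for every secret, the transcript is within statistical distance $\varepsilon+2^{-n}$ of one fixed distribution. The claim follows after enlarging $A$.
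\end{proof}

\begin{thm}\label{thm:random}
For every $\kappa\in(0,1)$ there are $C,c>0$ such that the following holds for $n\ge C$ and every prime $p\ge2^{n^C}$. Let $\alpha$ be a uniformly random tuple of distinct nonzero elements of $\F_p$. With probability at least $1-2^{-n}$,
\[
\Adv_m(\alpha,k)\le\exp(-cn/4^m)
\]
for all $\kappa n\le k\le n$ and all $1\le m\le\frac12\log_2n-\log_2\log_2n-C$.
\end{thm}
\begin{proof}
Take $A$ from Proposition~\ref{prop:leak}; we may assume it is an integer. By Theorem~\ref{thm:count-random}, $L(n/A,n^A)\le\exp(O(\log^2n))$ with the stated probability. Then $\alpha$ is $(2^m,A)$-admissible whenever $2^m\le n$, and
\[
\Adv_m(\alpha,k)\le\exp\big(O(\log^2n)-n/(A4^m)\big).
\]
In the stated range $n/4^m\ge4^C\log_2^2n$. For large $C$ the first term is at most half the second.
\end{proof}

\begin{thm}\label{thm:every}
For every $\kappa\in(0,1)$ there is $c>0$ such that the following holds for large $n$, every prime $p\ge n^n$ and every tuple $\alpha$ of distinct nonzero elements. If $\kappa n\le k\le n$ and $1\le m\le c\log_2n$, then $\Adv_m(\alpha,k)\le\exp(-cn/4^m)$.
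\end{thm}
\begin{proof}
For small $c$, Theorem~\ref{thm:count-every} gives $L(n/A,2^{Am})\le\exp(n^{1/3})$. Also $p\ge2^{Amn}$ and $n/4^m\ge\sqrt n$. Apply Proposition~\ref{prop:leak}.
\end{proof}

The matching attack is folklore, and we include its analysis.

\begin{prop}\label{prop:attack}
For all $p$, $\alpha$, $k$ and $m\ge2$, we have $\Adv_m(\alpha,k)\ge\frac12\exp(-\pi^2k/4^m)$. In particular the advantage exceeds $0.4$ once $m\ge\frac12\log_2k+3$.
\end{prop}
\begin{proof}
By Lagrange interpolation, $s=x_1+\dots+x_k$, where $x_i$ is a nonzero multiple of the $i$-th share. Let party $i\le k$ leak the $2^m$-th root of unity $\phi(x_i)$ nearest to $e(x_i)$. Put $\Psi(s)=\E[\prod_i\phi(x_i)\mid s]$. For uniform $s$ the $x_i$ are independent and uniform, so
\[
|\E_s(\Psi(s)-\Psi(0))e(-s)|=|\E_x\phi(x)e(-x)|^k\ge\cos(\pi/2^m)^k\ge\exp(-\pi^2k/4^m).
\]
Finally, $|\Psi(s)-\Psi(0)|\le2\Adv_m(\alpha,k)$ for every $s$.
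\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:count-every}}\label{app:every}
We must count the polynomials $P$ of degree less than $(1-\tau)n$ with $P(\alpha_i)\in S_i$ for all $i$, where $|S_i|\le\ell$. Call these witnesses too. The interpolation is that of~\cite{BCPZZ26}, and the lifting of solutions follows~\cite{Kop15}. We give the details because $\ell$ grows with $n$ and the bound must not depend on $p$.

\paragraph{Interpolation.}
Put $\theta=\tau/5$. Choose an integer $r=\ell^{O(1)}$ with $30\,\ell\,\theta^{-4}r^{-\theta/(1+\theta)}<1$. Put
\[
q=r^3,\qquad H=\sum_{j=1}^{r-1}\frac1j,\qquad\Omega=\frac{(1+\theta)rq}H,\qquad B=2q.
\]
For large $C$ we have $B\le n<p$. For $c=(c_2,\dots,c_r)$ define its weight as $\sum_j(j-1)c_j$. Let $\mathcal C$ be the set of nonnegative integer vectors of weight at most $\Omega$ with $\sum_jc_j\le(1+2\theta)q$.

The real simplex of weight at most $\Omega$ has volume $v=\Omega^{r-1}/((r-1)!)^2$. On it, $\sum_jc_j$ has mean $\Omega H/r=(1+\theta)q$. Markov's inequality and rounding down give $|\mathcal C|\ge\theta v/2$. By comparing unit cubes with a larger simplex, the number of nonnegative integer vectors of weight at most $\Omega+q$ is at most
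\[
v\Big(1+\frac{q+r^2}\Omega\Big)^{r-1}\le v\exp(2)\,r^{1/(1+\theta)}.
\]

We seek a nonzero $\Psi(X,Y_0,\dots,Y_r)$ spanned by the monomials $X^uY_0^{b_0}Y_1^{b_1}Y^c$ with $u<\theta qn$, $b_0,b_1<\theta q$ and $c\in\mathcal C$. There are at least $\theta^4q^3nv/2$ of these. For each $i$ and each $s\in S_i$, we require that $T^q$ divide $\Psi$ after the substitution
\[
X=\alpha_i+T,\qquad Y_0=s-\sum_{j=1}^r(-T)^jY_j+T^{r+1}E.
\]
A monomial $T^aE^{a'}Y_1^bY^{c'}$ of the result with $a<q$ has $a'\le q/r$, $b<q$, and $c'$ of weight at most $\Omega+q$. So there are at most $n\ell\cdot(2q^3/r)\cdot v\exp(2)r^{1/(1+\theta)}$ linear conditions. By the choice of $r$ this is less than the number of monomials, and $\Psi$ exists.

Let $P$ be a witness, with Hasse derivatives $P^{[j]}$. Taylor's formula gives $P(\alpha_i)=\sum_j(-T)^jP^{[j]}(\alpha_i+T)$. Hence $\Psi(X,P,P^{[1]},\dots,P^{[r]})$ vanishes to order $q$ at every $\alpha_i$. Its degree is less than $(\theta+(1+4\theta)(1-5\theta))qn<qn$, so it is zero. The total $Y$-degree of $\Psi$ is at most $B$.

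\paragraph{Lifting.}
For each witness $P$, consider the nonzero iterated $Y$-derivatives of $\Psi$, including $\Psi$ itself, that vanish on $P$. Choose one, $\Psi'$, of least $Y$-degree. This splits the witnesses into at most $(B+1)^{r+1}$ classes. Fix a class. The polynomial $\Psi'$ involves some $Y$-variable; let $Y_j$ be the last one, and put $S=\partial\Psi'/\partial Y_j$. Since $B<p$, the polynomial $S$ is nonzero. By minimality it does not vanish identically on any $P$ in the class.

Differentiating the equation $\Psi'=0$ gives $(P^{[j]})'=-U/S$, where $U(X,Y_0,\dots,Y_j)$ has $Y$-degree at most $B$. Also $(P^{[i]})'=(i+1)P^{[i+1]}$ for $i<j$. So $S\cdot d/dX$ acts on polynomials in $X,P,\dots,P^{[j]}$ by a rule that is the same throughout the class and raises the $Y$-degree by at most $B$. By induction, the $t$-th derivative of $P$ is $N_t/S^{2t}$, where $N_t$ depends only on the class and has $Y$-degree at most $2Bt+1$.

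Choose $x_0\in\overline\F$ at which $S$ is nonzero for every $P$ in the class. Associate with $P$ the point $\mathbf y_P=(P(x_0),\dots,P^{[j]}(x_0))$. Since $\deg P<n<p$, Taylor expansion at $x_0$ shows that $\mathbf y_P$ determines $P$. It also gives polynomials $F_{i,s}$ on $\overline\F^{\,j+1}$, of degree at most $\Delta=2Bn+1$, such that $F_{i,s}(\mathbf y_P)=0$ exactly when $P(\alpha_i)=s$.

\paragraph{Reduction.}
We claim that an irreducible variety $V$ of dimension $t$ contains at most $(\ell\Delta)^t\deg V$ of the points $\mathbf y_P$. This is clear if it contains at most one. Otherwise two of its witnesses differ at some $\alpha_i$, so no $F_{i,s}$ vanishes on all of $V$. By the pigeonhole principle, for some $s\in S_i$ at least a $1/\ell$ fraction of its witnesses lie on $V\cap\{F_{i,s}=0\}$. By B\'ezout's theorem, the components of this intersection have dimension $t-1$ and total degree at most $\Delta\deg V$. Induction proves the claim.

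Take $V$ to be the whole space and sum over the classes. This gives at most $((B+1)\ell\Delta)^{r+1}\le n^{\ell^C}$ witnesses. \qed

\section{Proofs of Lemma~\ref{lem:dual} and Lemma~\ref{lem:spectrum}}\label{app:aux}
\begin{proof}[Proof of Lemma~\ref{lem:dual}]
(1) An affine substitution is absorbed into the $u_\omega$ and $\theta$. Taking $u_\omega=1$ whenever $\omega_d=1$ shows that $\cD_{d-1}\subseteq\cD_d$. If $\deg P\le d$, then $\sum_\omega(-1)^{|\omega|}P(x+\omega\cdot h)$ does not depend on $x$. So $e(P(x))$ is a function of $h$ times $\prod_{\omega\ne0}e(-(-1)^{|\omega|}P(x+\omega\cdot h))$. Multiplication by $e(P)$ therefore preserves $\cD_d$, and it multiplies the first slot by $e(P)$. The other claims follow.

(2) In $\E_{h\in\F^d}|\E_x\Delta_hf|^2$, regard one of the two conjugate factors as $\theta(h)$ and expand the other. The result is $\langle f,a\rangle$ for some $a\in\cD_d$.

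(3) The case $u=a$ follows from $|\E\,ae(-P)|\le\|ae(-P)\|_{U^d}$. For the other case, by (1) it suffices to show $|\E a|\le\|u\|_{U^d}$. Apply~\eqref{eq:box} on the space of pairs $(x,h)$, with $F=u(x+h_1)$. The factor $\theta$ is invariant under translating $x$. Every other factor has $\omega_j=1$ for some $j\ge2$, and is invariant under $(x,h_j)\mapsto(x+t,h_j-t)$. Each of these $d$ directions translates $x+h_1$ by $t$.

(4) Averaging over $h_d$ turns the factors with $\omega_d=1$ into a bounded function of $h_1,\dots,h_{d-1}$ alone. This gives the claims about $a^{(y)}$. For the inequality, write $\prod_ia_i(g(\alpha_i))=\E_{\mathbf h}\theta(\mathbf h)\Omega_{\mathbf h}(g)$, with an independent $h$ for each $i$. The left side is at most
\[
\E_{\mathbf h}|\E_g\Phi\,\Omega_{\mathbf h}|^2\le\E_{\mathbf h}\E_{y\in V}\E_g\Delta_y(\Phi\,\Omega_{\mathbf h})(g).
\]
Now average over $\mathbf h$.
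\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
Put $\eta=N^{-2^{d-1}}/2$. For $h\in\F^{d-2}$ let $v_h=\Delta_hu$ and $t_h=(d-1)!\,h_1\cdots h_{d-2}$. Define $A_h(y,\xi)=\E_x\Delta_yv_h(x)e(-t_h\xi x)$. Then
\[
\|\Delta_yu\cdot e(-\xi x^{d-1})\|_{U^{d-1}}^{2^{d-1}}=\E_h|A_h(y,\xi)|^2.
\]
Since $\Pr[t_h=0]\le d/p\le\eta$, every $\mathbf a\in\Gamma(u)$ has $\E_h1_{t_h\ne0}|A_h(\mathbf a)|^2\ge\eta$. By Parseval's identity, a vertical line contains at most $1/\eta$ points of $\Gamma(u)$.

(1) Let $X\subseteq\Gamma(u)$ have $|X|\ge p/N$. Choose $h$ with $t_h\ne0$ and $\sum_{\mathbf a\in X}|A_h(\mathbf a)|^2\ge\eta|X|$. For $\mathbf a=(y,\xi)$ define the unitary operator $T_{\mathbf a}w(x)=w(x+y)e(-t_h\xi x)$. Put $Q=\sum_{\mathbf a\in X}\overline{A_h(\mathbf a)}\,T_{\mathbf a}$. Then $\langle Qv_h,v_h\rangle\ge\eta|X|$, so $\mathrm{tr}(QQ^*QQ^*)\ge\eta^4|X|^4$.

The trace of $T_{\mathbf a_1}T_{\mathbf a_2}^*T_{\mathbf a_3}T_{\mathbf a_4}^*$ has modulus $p$ if $\mathbf a_1-\mathbf a_2=\mathbf a_4-\mathbf a_3$, and is zero otherwise. So $X$ has at least $\eta^4|X|^3/N$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem it contains an $N^{O(1)}$-regular subset. Remove such subsets until fewer than $p/N$ points remain. Since $|\Gamma(u)|\le p/\eta$, this takes $N^{O(1)}$ steps.

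(2) The line is not vertical, so it has the form $\xi=\lambda y+\lambda'$. Put $u'=u\,e(-\lambda x^d/d)$. With $h$ now ranging over $\F^{d-1}$,
\begin{align*}
2\eta\beta&\le\E_y\|\Delta_yu\cdot e(-(\lambda y+\lambda')x^{d-1})\|_{U^{d-1}}^{2^{d-1}}\\
&=\E_h\,e(-(d-1)!\,\lambda'h_1\cdots h_{d-1})\,|\E_x\Delta_hu'(x)|^2\le\|u'\|_{U^d}^{2^d}.
\end{align*}
By Lemma~\ref{lem:dual}(2), the last quantity is at most $\|u'\|_{\cD_{d-1}}\le\|u\|_{\cE_d}$.
\end{proof}

\end{document}
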